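# Sparse cone surfaces and discrete actions of mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the domain of discontinuity of the mapping class group in the space of $\mathrm{PU}(1,1)$-representations of a punctured surface with prescribed rotations $2a_0,\dots,2a_n\in\,]0,2\pi[$ around the punctures. The genus, the number of punctures, and the angles are arbitrary. Up to a change of orientation, the domain consists of the holonomies of those hyperbolic surfaces with apex curvatures $2a_j$ whose cone points satisfy $\operatorname{dist}(c_j,c_k)>\log(\cot\frac{a_j}2\cot\frac{a_k}2)$ for $j\ne k$. As a consequence, we list all components on which the action is discrete. For the sphere with four cone points, this list is due to Anan'in, Grossi, Lee, and dos Reis.

## 1. Introduction

In [AGLR], S. Anan'in, C. H. Grossi, J. Lee, and J. dos Reis looked for a hyperbolic counterpart of Thurston's spaces of flat cone spheres. The first step of their project asks on which components of the space of relations among $n+1$ rotations of the hyperbolic plane the braid group acts discretely. They answered this for $n=3$ [AGLR, Theorem 4.6.3] by studying a cubic surface. They also described the space of cone spheres as a quotient of such a component when all cone angles are at most $\pi$ [AGLR, Theorem 5.1].

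**1.1. Problem.** For arbitrary $n$ and arbitrary genus, on which components is the action discrete? On the other components, what is the largest open set where it is discrete?

**1.2. Outline.** We answer both questions. Let $\Sigma$ be a closed oriented surface of genus $g$ with marked points $c_0,\dots,c_n$, where $n\geqslant0$ and $N:=3g-2+n\geqslant1$. Denote by $T$ and $M$ the Teichmüller space and the pure mapping class group of $\Sigma^\circ:=\Sigma\setminus\{c_0,\dots,c_n\}$. A *curve* is an isotopy class of nontrivial nonperipheral simple closed curves in $\Sigma^\circ$.

Let $G=\mathrm{PU}(1,1)\simeq\mathrm{PSL}_2\mathbb R$ act on the hyperbolic plane $\mathbb H$. For $a\in\,]0,\pi[^{n+1}$, let $R(a)$ be the space of conjugacy classes of representations $\varrho:\pi_1\Sigma^\circ\to G$ that send a clockwise loop around $c_j$ to a counterclockwise rotation by $2a_j$. For $g=0$, the spaces and groups of [AGLR] differ from these only by finitely many relabelings, which do not affect discreteness. Conjugating by a reflection, we get the *mirror* $\overline\varrho\in R(\overline a)$, where $\overline a_j:=\pi-a_j$.

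Put $A(a):=2\sum_ja_j+4\pi(g-1)$. If $A(a)>0$, every $X\in T$ carries a unique conformal hyperbolic metric with cone angles $2\pi-2a_j$ at the $c_j$'s [McO], [Tro]. Its area is $A(a)$, and we denote its holonomy by $h_aX\in R(a)$. We call $X$ *sparse* if
$$\operatorname{dist}_X(c_j,c_k)>r(a_j)+r(a_k)\quad\text{for all }j\ne k,\qquad r(t):=\log\cot\tfrac t2 .$$
The inequality is automatic when $a_j+a_k\geqslant\pi$. Let $T_s(a)\subset T$ be the set of sparse surfaces, with $T_s(a):=\varnothing$ if $A(a)\leqslant0$.

**1.2.1. Toy example.** Take $g=0$ and $a=(a_0,\frac{3\pi}4,\frac{3\pi}4,\frac{3\pi}4,\frac{3\pi}4)$. If $a_0\geqslant\frac\pi4$, then $h_aT$ is a component, and it is the only one with a discrete action. If $a_0<\frac\pi4$, there is no such component. The action remains discrete on the holonomies of the spheres in which $c_0$ is farther than $\log(\cot\frac{a_0}2\tan\frac\pi8)$ from the other cone points, and on no larger open set.

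**1.2.2. General case.** Theorem 5.3 says that holonomy and mirror holonomy identify $T_s(a)\sqcup T_s(\overline a)$ with the largest open subset of $R(a)$ on which $M$ acts properly discontinuously. Almost every other point has a nondiscrete orbit.

Theorem 5.4 says that, up to taking mirrors, the action on a whole component $C$ is properly discontinuous iff $A(a)>0$, $C=h_aT$, and $a_j+a_k\geqslant\pi$ for all $j\ne k$. Then $C/M$ is the space of cone surfaces. This extends [AGLR, Theorem 4.6.3] to all $g$ and $n$. It also gives the exact range of angles in which holonomy identifies the space of cone surfaces with the quotient of a component.

We do not study ergodicity. Nor do we decide, outside the range of Theorem 5.4, for which $a$ sparse surfaces exist.

**1.2.3. Brief sketch of the exposition.** Let $\Omega$ be the set of representations whose energy is a proper function on $T$. In Section 3 we show that $\Omega$ is open, even when $a$ varies, and that each of its points is, up to mirror, the holonomy of a unique cone surface.

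The main difficulty is to prove that a sparse surface has its holonomy in $\Omega$. When cone angles exceed $\pi$, arcs between cone points need not have geodesic representatives, so their developed endpoints could be close. In Section 4 we show that a shortest fundamental polygon is embedded. This bounds the developed length of every simple arc from below and lets us deform a sparse surface to an orbifold without leaving $\Omega$. Finally, an integration over pants decompositions shows that almost every point outside $\Omega$ is recurrent.

**1.3. Related works.** For $N=1$, see also [Gol2], [MPT], and [McS]. A. K. Nair [Nai] proved simple-stability for the holonomies of a class of cone surfaces. G. Mondello described the components of nonzero volume [Mon2] and observed that holonomy maps fail to be proper once two cone angles sum to more than $2\pi$ [Mon1].

B. Deroin and N. Tholozan [DT2] announce a work of Mondello and Tholozan that characterizes the holonomies when any two cone angles sum to at most $2\pi$. We have not seen that work and claim no priority for the identification of $h_aT$ with a component in this range. The converse in Theorem 5.4 and the description in Theorem 5.3 concern all angles and all components.

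The use of proper energy to obtain discrete actions comes from [GoW] and [Lab]. For closed surfaces, [DT2] shows that the energy of a nonmaximal representation is not proper, and Y. Lin [Lin] constructs a branched structure for any representation that is hyperbolic on all curves. Lemma 3.2 is a version of an estimate in [Min]. Section 4 applies Nielsen's idea of reduction to the polygon modifications of [AGLR]; the principle of geometrizing a representation through its orbit closure is discussed in [DT2]. The integration in Proposition 5.2 follows M. Mirzakhani [Mir].

## 2. Preliminary remarks

Let $\mathcal R:=\bigcup_aR(a)$, topologized as a set of conjugacy classes of representations. Normalizing the fixed point of one peripheral element, we see that $\mathcal R$ is the quotient of a locally compact metrizable space by a circle group. No $\varrho\in\mathcal R$ fixes a point of $\partial\mathbb H$, so $\varrho$ either fixes a point of $\mathbb H$ or is irreducible.

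We write $\tau_\varrho\gamma$ for the translation length of $\varrho\gamma$ and $\operatorname{sys}\varrho$ for its infimum over all curves $\gamma$. A representation is *totally hyperbolic* if it sends every curve to a hyperbolic isometry. A point $\varrho\in R(a)$ is *wandering* if it has a neighbourhood $U\subset R(a)$ with $mU\cap U\ne\varnothing$ for only finitely many $m\in M$. It is *recurrent* if $m_i\varrho\to\varrho$ for some distinct $m_i\in M$.

The irreducible points of $R(a)$ form a $2N$-manifold with an $M$-invariant symplectic form [GHJW]. The Hamiltonian flow of a conjugation-invariant function of $\varrho\gamma$ is a twist flow along $\gamma$ [Gol1]. "Almost every" refers to the symplectic measure $\mu$.

**2.1. Remark.** *Almost every $\varrho\in R(a)$ sends no curve to a parabolic, is irreducible on each piece of each pants decomposition, and has a finite stabilizer in $M$.*

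**Proof.** The complex $\mathrm{SL}_2$-character variety with fixed peripheral traces is irreducible of dimension $2N$, and the trace functions of nonperipheral multicurves form a basis of its coordinate ring [ChM], [Wha]. Lift the representations locally to $\mathrm{SL}_2\mathbb R$. Then a nonzero polynomial in the traces of distinct disjoint curves vanishes only on a null set, and so does $\operatorname{tr}\varrho\gamma\pm\operatorname{tr}\varrho\gamma'$ for $\gamma\ne\gamma'$. Parabolicity and reducibility on a pair of pants are conditions of the first kind. By the second kind, the stabilizer of almost every point fixes all curves, hence is finite. ∎

**2.2. Remark.** *Let $\gamma$ be a curve. If $\varrho\gamma$ is elliptic or trivial, then $\varrho$ is recurrent. If $\varrho\gamma$ is parabolic, then $\varrho$ is a limit of points of $R(a)$ at which $\gamma$ is elliptic. In particular, wandering points are totally hyperbolic.*

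**Proof.** In the first case, $(\varrho\gamma)^{k_i}\to1$ for some $k_i\to\infty$, and we apply the $k_i$th powers of the Dehn twist.

In the second case, $\varrho$ is nonabelian on each component of $\Sigma^\circ\setminus\gamma$. Indeed, either the component has a puncture, whose image is elliptic, or $\gamma$ is a product of commutators in it. By the Mayer–Vietoris sequence, the infinitesimal twist by the traceless part of $\varrho\gamma$ is nonzero. This twist is the Hamiltonian vector of $\operatorname{tr}\varrho\gamma$, so the trace has a nonzero differential. ∎

Let $\alpha$ be an arc with ends at marked points. The ends of a lift of $\alpha$ determine two peripheral elements, and we denote by $|\alpha|_\varrho$ the distance between their fixed points in $\mathbb H$.

**2.3. Remark** (cf. [AGLR, Remark 2.4]). *Let $\gamma$ surround a simple arc $\alpha$ from $c_j$ to $c_k$, $j\ne k$. Then $\varrho\gamma$ is hyperbolic iff $|\alpha|_\varrho>|r(a_j)+r(a_k)|$. In this range, $\tau_\varrho\gamma$ increases with $|\alpha|_\varrho$.*

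**Proof.** We have $\cosh r(t)=1/\sin t$ and $\sinh r(t)=\cot t$. So the half-trace of the product of the two rotations is
$$\cos a_j\cos a_k-\sin a_j\sin a_k\cosh|\alpha|_\varrho=-1-\sin a_j\sin a_k\Big(\cosh|\alpha|_\varrho-\cosh\big(r(a_j)+r(a_k)\big)\Big).$$
It never exceeds $\cos(a_j+a_k)<1$. ∎

**2.4. Volume.** Let $S$ be a compact connected oriented surface of genus $g_S$ with $\chi(S)<0$ and nonempty boundary $b_1,\dots,b_l$. Lift $\varrho:\pi_1S\to G$ to the universal cover of $G$. The *volume* $\operatorname{vol}\varrho$ is $2\pi$ times the sum of the translation numbers of the $b_i$'s, where a full counterclockwise turn counts as $1$.

The volume is continuous, invariant under mapping classes, and additive under cutting along curves. It changes sign under taking mirrors. If it equals $2\pi|\chi(S)|$, then $\varrho$ is the holonomy of a positively oriented complete hyperbolic structure [BIW]. For $\varrho\in\mathcal R$, it is the signed area of any equivariant map to $\mathbb H$ that is constant near the punctures (see [DT1]).

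Suppose that no $\varrho b_i$ is parabolic. Put $k_i:=0$ if $\varrho b_i=1$ and $k_i:=2\pi$ if $\varrho b_i$ is hyperbolic. Otherwise, let $k_i\in\,]0,2\pi[$ be its counterclockwise rotation angle. With $A(S):=\sum_ik_i+4\pi(g_S-1)$, the definition of the volume and the refined Milnor–Wood inequality [DT1, Theorem 1] give
$$\operatorname{vol}\varrho\equiv A(S)\pmod{2\pi},\qquad\operatorname{vol}\varrho\leqslant\max\big(0,A(S)\big).\tag{2.5}$$
We call $\varrho\in R(a)$ *extremal* if $\operatorname{vol}\varrho=A(a)>0$. The extremal points form an open and closed $M$-invariant subset of $R(a)$ that contains $h_aT$.

**2.6. Remark.** *Let $\varrho\in R(a)$ be extremal.*

**a.** *No curve has trivial image. If some curve has elliptic image, then $a_j+a_k<\pi$ for some $j\ne k$.*

**b.** *If we cut $\Sigma^\circ$ along disjoint curves with hyperbolic images, then every piece $S$ has volume $A(S)$.*

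**Proof.** **a.** Cut along the curve. The numbers $A(S)$ of the pieces sum to $A(a)-\kappa$, where $\kappa=2\pi$ in the elliptic case and $\kappa=4\pi$ in the trivial case. By (2.5), there must be two pieces $S_1,S_2$. One of them, say $S_2$, has positive volume, which is therefore at most $A(S_2)$. So the volume of $S_1$ is at least $A(S_1)+\kappa$, and (2.5) yields $A(S_1)\leqslant-\kappa$. Hence $S_1$ is a disc with at least two marked points, whose $2a_j$'s sum to at most $4\pi-\kappa-k$, where $k$ is the number attached to the curve. This is impossible if $\kappa=4\pi$. If $\kappa=2\pi$, then $k>0$ and the claim follows.

**b.** Every piece has a hyperbolic boundary, so $A(S)>-2\pi$. By (2.5), its volume is at most $A(S)$. Both the volumes and the $A(S)$'s sum to $A(a)$. ∎

**2.7. Remark.** *The map $(a,X)\mapsto h_aX$ is a local homeomorphism from $\{A>0\}\times T$ to $\mathcal R$. For fixed $X$, the cone metric is nondecreasing in each $a_j$.*

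**Proof.** For the first claim see [Luo], [Mon1]; a local inverse is obtained by moving the vertices of a geodesic triangulation. For the second, let $a\leqslant a'$ and let $u$ be the logarithm of the ratio of the $a$-metric to the $a'$-metric. Then $u$ is bounded above and strictly subharmonic where it is positive. So $\max(u,0)$ extends subharmonically to the closed surface, and it must vanish. ∎

**2.8. Remark.** *If $A(a)>0$ and $a_j+a_k<\pi$ for some $j\ne k$, then $T_s(a)\ne T$.*

**Proof.** Take a triangle with a side of small length $t$ and adjacent angles $a_j,a_k$. As $t\to0$, its diameter tends to $0$ and its third angle $\varphi_t$ tends to $\pi-a_j-a_k$ from below. Take a cone surface of genus $g$ and fixed conformal type with angles $2\varphi_t$ and $2\pi-2a_l$, $l\ne j,k$. For small $t$, two copies of the triangle form an embedded bigon around the first cone point. Remove the bigon and glue its sides. In the resulting surface, $\operatorname{dist}(c_j,c_k)\leqslant t<r(a_j)+r(a_k)$. ∎

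## 3. Technical lemmas

We equip $T$ with the Teichmüller metric. Let $Y\in T$ and $\varrho\in\mathcal R$, and let $f$ be a locally Lipschitz equivariant map from the universal cover of the punctured surface $Y$ to $\mathbb H$. In conformal coordinates, with target metric $\lambda^2|dw|^2$, put
$$H:=\lambda^2|f_z|^2,\qquad L:=\lambda^2|f_{\overline z}|^2,\qquad q:=\lambda^2f_z\overline{f_{\overline z}}\,dz^2 .$$
The *energy* of $f$ is $\int_Y(H+L)$. It is finite if $f$ is constant near the punctures.

Since $\varrho$ fixes no point of $\partial\mathbb H$, there is a harmonic map of least energy $E(Y,\varrho)$ [Cor], [KoS]. It is unique: by convexity of the energy, two minimizers would provide an invariant oriented geodesic, which an elliptic element does not allow. Its differential $q=q(Y,\varrho)$ is holomorphic, and $\|q\|:=\int_Y|q|<\infty$. Clearly, $E$ is invariant under $M$ and under taking mirrors.

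**3.1. Lemma.** **a.** *Every equivariant map of finite energy satisfies $\int_Y(H-L)=\operatorname{vol}\varrho$.*

**b.** *If $Y_i$ converges, $\varrho_i\in R(a)$, and $E(Y_i,\varrho_i)$ is bounded, then a subsequence of $\varrho_i$ converges.*

**c.** *Both $E$ and $q$ are continuous on $T\times\mathcal R$. The function $E(\cdot,\varrho)$ is $C^1$, and $\|dE\|=4\|q\|$.*

**d.** *If a curve $\gamma$ has length $\ell$ in the complete hyperbolic metric of $Y$, then $(\tau_\varrho\gamma)^2\leqslant\ell e^{\ell/2}E(Y,\varrho)$.*

**Proof.** Near $c_j$, use cylinder coordinates $(s,\varphi)$. Let $p$ be the corresponding fixed point and let $e(s)$ be the energy of $f$ over $[s,s+1]$. The rotation moves any $x\in\mathbb H$ by at least $2\sin a_j\operatorname{dist}(x,p)$. Hence the integral of $\operatorname{dist}^2(f,p)$ over $[s,s+1]$ is $O(e(s))$. Contract $f$ towards $p$ along geodesics by a factor that falls linearly from $1$ to $0$ on $[s,s+1]$, and extend it by $p$. Beyond the level $s$, the new map has energy $O(e(s))$. Letting $s\to\infty$, we obtain **a**. We also see that $E$ is the infimum over maps constant near the punctures. Such maps deform with $(Y,\varrho)$, so $E$ is upper semicontinuous.

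Suppose that $Y_i$ and the angles of $\varrho_i$ converge and that the energies are bounded. By the interior estimates for harmonic maps to $\mathbb H$, suitably normalized minimizers subconverge smoothly on compact sets, and the representations converge along with them. This gives **b**. The energy of the limit map is at most $\liminf E(Y_i,\varrho_i)$, so by upper semicontinuity it is the minimizer. Thus $E$ and $q$ are continuous.

A Beltrami differential $\nu$ changes the energy of the fixed map $f$ by $-4\operatorname{Re}\int q\nu+O(\|\nu\|_\infty^2)$. So $-4\operatorname{Re}q$ is a superdifferential of $E(\cdot,\varrho)$ at every point. Being continuous, it is the differential, and **c** follows.

The conformal metric $2(H+L)|dz|^2$ has area $2E$ and dominates the pulled-back metric. So the extremal length of $\gamma$ is at least $(\tau_\varrho\gamma)^2/2E$. By Maskit's inequality, it is at most $\frac\ell2e^{\ell/2}$. ∎

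**3.2. Lemma.** *$E\leqslant K+2\|q\|$, where $K:=2\pi|\chi(\Sigma^\circ)|$.*

**Proof.** As $H+L\leqslant|H-L|+2|q|$, it suffices to show that $\int|H-L|\leqslant K$ for a nonconstant minimizer. Away from zeros, the Bochner formulae read $\frac12\Delta\log H=H-L$ and $\frac12\Delta\log L=L-H$. By Kato's inequality, $W:=\max(H,L)$ satisfies $\frac12\Delta\log W\geqslant|H-L|$ in the sense of distributions; its isolated zeros contribute positive masses.

On the cylinder at $c_j$, the mean $w_j(s)$ of $\log W$ over a circle is therefore convex. By Jensen's inequality, $e^{w_j}$ is integrable, so $w_j'\leqslant0$. The Gauss–Bonnet formula for $W|dz|^2$ on the truncated surface gives $\int\frac12\Delta\log W=K+\pi\sum_jw_j'(s)\leqslant K$. ∎

**3.3. Lemma.** *Let $\varrho\in R(a)$ and $\operatorname{vol}\varrho\geqslant0$. At any critical point $Y$, the function $E(\cdot,\varrho)$ attains its minimum, which equals $\operatorname{vol}\varrho$. If there is such a point, then*

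- *$E(\cdot,\varrho)\equiv0$ when $\operatorname{vol}\varrho=0$;*
- *the critical set is $h_a^{-1}\varrho$ when $\varrho$ is extremal;*
- *in the remaining case, every critical point is the centre of a nonconstant holomorphic disc of critical points.*

**Proof.** If $q=0$, the minimizer $f$ is holomorphic or antiholomorphic. By Lemma 3.1a, it is holomorphic and has energy $\operatorname{vol}\varrho$, and no equivariant map on any surface has smaller energy. Conversely, a holomorphic equivariant map of finite energy is the minimizer. If $\operatorname{vol}\varrho=0$, then $f$ is constant.

Let $\operatorname{vol}\varrho>0$. Take the disc model centred at a value of $f$, or at the fixed point in the case of a puncture. As $f$ is bounded, it has the form $z^\beta$ in a suitable local coordinate. Here $\beta=1+l$ at an unmarked point and $\beta=1-a_j/\pi+l$ at $c_j$, with an integer $l\geqslant0$. By Gauss–Bonnet, $\operatorname{vol}\varrho=A(a)-2\pi\sum l$. This settles the extremal case.

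Otherwise, $\beta>1$ somewhere. Replace $f$ there by $f_t:=z^\beta(1+t\eta(z)/z)$, where $\eta$ is a cutoff function equal to $1$ near $0$ and $t\in\mathbb C$ is small. The map $f_t$ is $\varrho$-equivariant and has finite energy. Its Beltrami coefficient is small, is supported in an annulus, and is holomorphic in $t$. So $f_t$ is holomorphic on some $Y_t\in T$ that depends holomorphically on $t$, and $Y_t$ is critical.

The map $f_t$ has a critical point at $z=-t(\beta-1)/\beta$, with a critical value of modulus $c|t|^\beta$, $c>0$. If $Y_t$ were constant, then by uniqueness all the $f_t$'s would have the same countable set of critical values, a contradiction. ∎

A nonempty compact subset of $\mathbb C^N$ cannot contain a nonconstant holomorphic disc centred at each of its points, as one sees at a point farthest from the origin. We refer to this as the *maximum principle*.

Denote by $\Omega\subset\mathcal R$ the set of all $\varrho$ such that $E(\cdot,\varrho)$ is proper.

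**3.4. Lemma.** *The set $\Omega$ is open in $\mathcal R$, and $M$ acts on it properly discontinuously. If $\varrho\in\Omega\cap R(a)$ and $\operatorname{vol}\varrho\geqslant0$, then $\varrho=h_aX$ for a unique $X\in T$.*

**Proof.** Fix a representation and suppose that $dE\ne0$ on $\{E\geqslant b\}$. A partition of unity gives a smooth vector field on $T$ of norm at most $1$ along which $E$ decreases at rate at least $\frac12\|dE\|$ on this set. The field is complete. If every trajectory reaches $\{E\leqslant b\}$, then this sublevel set is a retract of $T$, hence connected.

For $b\geqslant K+1$, Lemma 3.2 shows that the rate is at least $1$. So, for *every* representation, $\{E\leqslant b\}$ is connected, and every $Y$ is within distance $E(Y)$ of it.

Let $\varrho\in\Omega$ and $Y_0\in T$. Choose $b>\max(K+1,E(Y_0,\varrho))$ and a closed ball $B$ centred at $Y_0$ with $E(\cdot,\varrho)>b$ on $\partial B$. These inequalities persist for $\varrho'$ near $\varrho$. By connectedness, $\{E(\cdot,\varrho')\leqslant b\}\subset B$. Hence $E(Y,\varrho')\geqslant\operatorname{dist}(Y,B)$ for all $Y$. Thus $\Omega$ is open and the properness is locally uniform. If $\varrho$ and $m\varrho$ lie in a given compact subset of $\Omega$, then $E(m^{-1}Y_0,\varrho)=E(Y_0,m\varrho)$ is bounded. So $m^{-1}Y_0$ is bounded, which leaves finitely many $m$.

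For $\varrho\in\Omega$, the critical set is nonempty and compact. As $T$ is a domain in $\mathbb C^N$, Lemma 3.3 and the maximum principle show that $\varrho$ is extremal if $\operatorname{vol}\varrho\geqslant0$. The retraction above applies to every $b>\operatorname{vol}\varrho$. So $h_a^{-1}\varrho$ is a nested intersection of compact connected sets. It is discrete by Remark 2.7, hence a single point. ∎

**3.5. Lemma.** *Let $\varrho$ be totally hyperbolic. Suppose that, for every $b$, only finitely many pants decompositions have $\tau_\varrho\leqslant b$ on all their curves. Then $\varrho\in\Omega$.*

**Proof.** Let $E(Y_i,\varrho)$ be bounded. By Bers' theorem, each $Y_i$ has a pants decomposition of uniformly bounded length. By Lemma 3.1d, after passing to a subsequence, it is a fixed decomposition $\Pi$, and its lengths are also bounded away from $0$. So $m_iY_i$ is bounded for suitable products $m_i$ of Dehn twists along $\Pi$.

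Choose a decomposition $\Pi'$ that fills together with $\Pi$. Then $m_i^{-1}\Pi'$ has bounded length on $Y_i$, so it takes finitely many values. Hence so does $m_i$, and $Y_i$ is bounded. ∎

**3.6. Lemma.** *Let $\varrho\in R(a)$ and $\operatorname{sys}\varrho>0$.*

**a.** *If $\varrho=h_aX$ for a unique $X$, then $\varrho\in\Omega$.*

**b.** *If $g=0$, then $\varrho$ or $\overline\varrho$ is extremal.*

**Proof.** Let $Z$ be the closure of $M\varrho$. On $Z$, the volume is constant and $\operatorname{sys}\geqslant\operatorname{sys}\varrho$. By Lemma 3.1d, Mumford's compactness theorem, and Lemma 3.1b, the sublevel sets of $E$ in $T\times Z$ are compact modulo $M$.

**a.** Suppose that $E(Y_i,\varrho)\leqslant b$ and $\operatorname{dist}(Y_i,X)\geqslant2i$. By Ekeland's variational principle, we can move $Y_i$ by at most $i$, without increasing $E$, so that $\|dE\|\leqslant b/i$ at $Y_i$. Along a subsequence, $(m_iY_i,m_i\varrho)\to(Y,\varrho')$ for some $m_i\in M$. Then $q(Y,\varrho')=0$, so $\varrho'=h_aY$. By Remark 2.7, $m_i\varrho=h_aX_i$ with $X_i\to Y$. By uniqueness, $X_i=m_iX$. Hence $\operatorname{dist}(Y_i,X)\to0$, a contradiction.

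**b.** We may assume that $\operatorname{vol}\varrho\geqslant0$. The function $E$ attains a positive minimum on $T\times Z$. The set where it does so projects to a nonempty compact subset of $T/M$. For $g=0$, the space $T/M$ is a domain in $\mathbb C^N$ covered by $T$. Lemma 3.3 and the maximum principle show that $\varrho$ is extremal. ∎

The last lemma is a collar lemma that needs no geodesic representatives. Put $z_j:=-2\cos a_j$, so that $z_j+z_k>0$ iff $a_j+a_k>\pi$.

**3.7. Lemma.** *For any $\varepsilon\in\,]0,1]$ and $b>0$, there is $\delta>0$ with the following property. Let $\varrho\in R(a)$ be extremal and totally hyperbolic, with $z_j\geqslant\varepsilon-2$ for all $j$. Let $\gamma$ be a curve such that $z_j+z_k\geqslant\varepsilon$ whenever $\gamma$ bounds a disc with exactly two marked points $c_j,c_k$. If some curve $\beta$ crossing $\gamma$ has $\tau_\varrho\beta\leqslant b$, then $\tau_\varrho\gamma\geqslant\delta$.*

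**Proof.** Put $x:=2\cosh\frac{\tau_\varrho\gamma}2$ and suppose that $x$ is close to $2$. Place $\beta$ in minimal position and cut the surface along $\gamma$. An arc of $\beta$, together with the boundary components that it meets, spans a pair of pants $P$. One boundary of $P$ is a copy of $\gamma$, and the other two are curves or are peripheral. By Remark 2.6b, $P$ has volume $A(P)$.

Lift the boundary holonomies of $P$ to the universal cover of $G$ with translation numbers $k_i/2\pi-1\in\,]{-1},0]$. Since the volume is $A(P)$, their product is the central element with translation number $-1$. Their traces in $\mathrm{SL}_2\mathbb R$ are $x,y,z$, where each of $y,z$ either exceeds $2$ or equals some $z_j$. So
$$y,z\geqslant\varepsilon-2,\qquad y+z\geqslant\varepsilon.\tag{3.8}$$

If there are elliptic boundaries, increase their traces until they exceed $2$, keeping the other traces fixed. This can be done by a continuous deformation of the representation of $\pi_1P$. Indeed, keep the matrix of $\gamma$ diagonal. An elliptic generator has nonzero off-diagonal entries, and its diagonal entries are determined by the traces. The inequalities (3.8) and the product of the lifts are preserved, and the translation numbers become $0$. So we arrive at volume $2\pi$, that is, at a positively oriented hyperbolic pair of pants with geodesic boundary.

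A lift of the arc joins two boundary lines of the universal cover of $P$, which we orient as the boundary. They determine two oriented axes in $\mathbb H$. At the end of the deformation, each axis lies on the left of the other. By the hexagon formulae, their distance $\Delta$ satisfies
$$\sinh^2\frac\Delta2=\frac{z+2}{x^2-4}\qquad\text{or}\qquad\sinh^2\frac\Delta2=\frac{(y+z)^2+(x-2)yz}{x^2-4},$$
according as the arc joins two different boundary components (then $y=x$) or returns to the same one.

These formulae compute the normalized scalar product of the traceless parts of the two hyperbolic matrices. This product is a rational function of the traces, so they hold throughout the deformation, and the axes are ultraparallel as long as the right-hand side is positive. By (3.8), $yz\geqslant-2(y+z+2)$. So both numerators are at least $\varepsilon^2/2$ once $x-2$ is small in terms of $\varepsilon$. Therefore, for $\varrho$ itself, each axis lies on the left of the other, at a distance at least $\Delta_0(x,\varepsilon)$, where $\Delta_0\to\infty$ as $x\to2$.

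Now consider the successive lifts of $\gamma$ crossed by a lift of $\beta$. By the above, each of their axes separates the previous one from the next one, and consecutive axes are at least $\Delta_0$ apart. The isometry $\varrho\beta$ shifts this sequence, so $\tau_\varrho\beta\geqslant\Delta_0$. ∎

## 4. Shortest polygons

A *cut system* consists of $n$ simple arcs from $c_0$ to $c_1,\dots,c_n$ and $2g$ simple loops at $c_0$, with disjoint interiors, that cut $\Sigma$ into a disc $D$. The polygon $D$ has $2n+4g\geqslant4$ sides. The corners that come from $c_0$ are called *basic*. Every side has a basic end.

Let $\varrho\in R(a)$. Lift $D$ to the universal cover of $\Sigma^\circ$, send each corner to the fixed point of its peripheral element, and send each side to a geodesic segment. We obtain a closed polygon $p:\partial D\to\mathbb H$. A side that comes from an arc $e$ has length $|e|_\varrho$.

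The following *modification* is that of [AGLR, Definition 4.3] when $g=0$. Let $v$ be a basic corner and let $[v',v'']$ be a side that comes from $e$.

- If $e$ is not a loop, name the ends so that $v'$ is basic.
- If $e$ is a loop, gluing its two sides turns $D$ into an annulus. Name the ends so that $v'$ and $v$ lie on the same boundary circle.

In both cases, replacing $e$ by the diagonal from $v$ to $v''$ gives a cut system. We call a cut system *reduced* for $\varrho$ if no modification replaces an arc by a shorter one.

**4.1. Lemma.** *Suppose that $\varrho$ sends no curve to an elliptic or trivial element. Then the polygon $p$ of a reduced cut system is a Jordan curve.*

**Proof.** First, distinct corners have distinct images. Indeed, they are joined in $D$ by an essential simple arc. If the images coincided, the boundary components of a regular neighbourhood of this arc would have elliptic or trivial holonomy. At least one of these components is a curve because $N\geqslant1$.

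For $u\in\partial D$, let $s(u)$ be the least distance from $pu$ to the image of a basic end of a side containing $u$. Let $v$ be any basic corner and let $u\in[v',v'']$, with the ends named as above. As the system is reduced, $\operatorname{dist}(pv,pv'')\geqslant\operatorname{dist}(pv',pv'')$. Hence
$$\operatorname{dist}(pv,pu)\geqslant\operatorname{dist}(pv,pv'')-\operatorname{dist}(pu,pv'')\geqslant\operatorname{dist}(pv',pu)\geqslant s(u).$$
So $s(u)=\min_v\operatorname{dist}(pv,pu)$ depends only on $pu$. If equality holds throughout and $u$ is not a corner, then $pv=pv'$, so $v=v'$. Thus:

$(*)$ If $u$ is not a corner, every basic corner $v$ with $\operatorname{dist}(pv,pu)=s(u)$ is an end of the side containing $u$.

Suppose that $pw=pu$, where $w$ is a corner and $u$ is not. Then $s(w)=s(u)>0$, so $w$ is not basic. Its two neighbours are basic, and their images are at distance $s(w)$ from $pw$. By $(*)$, they are the ends of one side, which is impossible as $D$ has at least four sides. So no corner shares its image with another point.

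Suppose finally that $pu=pu'$ for distinct points $u,u'$ that are not corners. They lie on different sides. By $(*)$, these sides have a common end $v$, and their images leave $pv$ in the same direction. Then the other end of the shorter side shares its image with a point of the longer one, a contradiction. ∎

**4.2. Proposition.** *Let $\varrho\in R(a)$ be extremal and send no curve to an elliptic element. Then $\varrho=h_aX$ for some $X\in T$. If $X$ is unique, then*
$$\operatorname{dist}_X(c_j,c_k)\leqslant|\alpha|_\varrho$$
*for every simple arc $\alpha$ from $c_j$ to $c_k$, $j\ne k$.*

**Proof.** Fix $w\geqslant1$. Let $\Lambda(\varrho,\mathcal S)$ be the total length of a cut system $\mathcal S$, where the arc ending at $c_1$, if there is one, is counted with weight $w$. Let $\Lambda_0$ be its infimum over all $\mathcal S$.

There are finitely many cut systems modulo $M$. So $\Lambda(m_i\varrho,\mathcal S)\to\Lambda_0$ for a fixed $\mathcal S$ and some $m_i\in M$. The side pairings generate $\pi_1\Sigma^\circ$ and take corners to corners, so a subsequence of $m_i\varrho$ converges to some $\varrho'$. For any $\mathcal S'$,
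$$\Lambda(\varrho',\mathcal S')=\lim\Lambda(\varrho,m_i^{-1}\mathcal S')\geqslant\Lambda_0=\Lambda(\varrho',\mathcal S).$$
Hence $\mathcal S$ is reduced for $\varrho'$. The representation $\varrho'$ is extremal. It has no elliptic curve because ellipticity is an open condition, and no trivial curve by Remark 2.6a. By Lemma 4.1, its polygon is a Jordan curve. The same then holds for $m_i\varrho$ with large $i$. Thus $\varrho$ itself has a Jordan polygon with $\Lambda\leqslant\Lambda_0+1$.

Glue the disc bounded by this polygon by means of the side pairings. We get a marked cone surface $X$ with holonomy $\varrho$ and signed area $\operatorname{vol}\varrho=A(a)>0$, so it is positively oriented. Its cone angles are positive and congruent to $2\pi-2a_j$ modulo $2\pi$. By Gauss–Bonnet, they equal $2\pi-2a_j$. Hence $\varrho=h_aX$.

For the inequality, relabel the points so that $j=0$ and $k=1$, and complete $\alpha$ to a cut system. Then $\Lambda_0\leqslant w|\alpha|_\varrho+c$ with $c$ independent of $w$. So $\operatorname{dist}_X(c_0,c_1)\leqslant|\alpha|_\varrho+(c+1)/w$. If $X$ is unique, it does not depend on $w$, and we let $w\to\infty$. ∎

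## 5. Discreteness of $M$

**5.1. Proposition.** *If $X\in T_s(a)$, then $h_aX\in\Omega$ and $\operatorname{sys}h_aX>0$.*

**Proof.** Choose an integer $l\geqslant3$ with $\pi-\frac\pi l\geqslant a_j$ for all $j$. Put $a_j(t):=(1-t)a_j+t(\pi-\frac\pi l)$ and $\varrho_t:=h_{a(t)}X$ for $t\in[0,1]$. Denote by $\operatorname{dist}_t$ the distance in the corresponding cone metric. It is nondecreasing in $t$ by Remark 2.7, while $r$ is decreasing. So $X$ is sparse for every $a(t)$.

The representation $\varrho_1$ uniformizes a compact orbifold. Passing to a finite manifold cover, we see that $\varrho_1\in\Omega$, because the energy of a Fuchsian representation is proper [GoW]. As $\Omega$ is open in $\mathcal R$, it suffices to prove the following: if $0\leqslant t_0<1$ and $\varrho_t\in\Omega$ for all $t>t_0$, then $\operatorname{sys}\varrho_{t_0}>0$ and $\varrho_{t_0}\in\Omega$.

For $t>t_0$, Lemma 3.4 and Remark 2.2 show that $\varrho_t$ is totally hyperbolic and that $X$ is the only cone surface with this holonomy. If $\varrho_{t_0}=h_{a(t_0)}X'$, then by Remark 2.7 we have $\varrho_t=h_{a(t)}X'_t$ with $X'_t\to X'$. Hence $X'=X$. By Lemma 3.6a, it remains to bound $\tau_{\varrho_{t_0}}\gamma$ from below for all curves $\gamma$.

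Suppose first that $\gamma$ surrounds an arc $\alpha$ from $c_j$ to $c_k$ with $a_j(t_0)+a_k(t_0)\leqslant\pi$. By Proposition 4.2, $|\alpha|_{\varrho_t}\geqslant\operatorname{dist}_t(c_j,c_k)\geqslant\operatorname{dist}_{t_0}(c_j,c_k)$ for $t>t_0$. In the limit,
$$|\alpha|_{\varrho_{t_0}}\geqslant\operatorname{dist}_{t_0}(c_j,c_k)>r\big(a_j(t_0)\big)+r\big(a_k(t_0)\big)\geqslant0 .$$
Remark 2.3 gives a positive lower bound that is independent of $\alpha$.

All other curves satisfy the hypothesis of Lemma 3.7 for every $t>t_0$, with a common $\varepsilon$, because the $z_j$'s are nondecreasing in $t$. Each of them crosses a member of a fixed finite filling family of curves, whose translation lengths are bounded for $t\in[0,1]$. So $\tau_{\varrho_t}\gamma\geqslant\delta$ with $\delta$ independent of $\gamma$ and $t$, and we pass to the limit. ∎

**5.2. Proposition.** *Almost every point of $R(a)\setminus\Omega$ is recurrent.*

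**Proof.** The nonrecurrent points are covered by countably many Borel sets of the form
$$W:=\big\{\varrho\in B\ \big|\ \#\{m\in M\mid m\varrho\in B\}\leqslant k\big\},$$
where $B$ is open and $k\in\mathbb N$. Every point of $R(a)$ lies in $mW$ for at most $k$ elements $m$. By Remarks 2.1 and 2.2, almost every point of $W$ is totally hyperbolic and irreducible on all pairs of pants. We show that almost every point of $W$ also satisfies the finiteness hypothesis of Lemma 3.5.

Fix a pants decomposition $\Pi=\{\gamma_1,\dots,\gamma_N\}$ and $b\in\mathbb N$. Let $V\subset R(a)$ consist of the points that are irreducible on the pants of $\Pi$ and have $\tau_i:=\tau_\varrho\gamma_i\in\,]0,b]$.

The boundary conjugacy classes determine an irreducible representation of a pair of pants up to at most four choices. The gluings along a hyperbolic element form one orbit of its centralizer $\mathbb R$. So each fibre of $(\tau_1,\dots,\tau_N):V\to\,]0,b]^N$ is a union of a bounded number of orbits of the twist flows. These flows commute, act freely, and are Hamiltonian for the $\tau_i$'s. Hence $\mu$ is a constant multiple of $\prod_id\tau_i\,dt_i$, where $t_i$ is the twist parameter. The Dehn twist along $\gamma_i$ shifts $t_i$ by $\tau_i$. Therefore, some Borel set $F\subset V$ of finite measure meets every orbit in $V$ of the group generated by these Dehn twists.

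For a given $\varrho$, the number of decompositions $m^{-1}\Pi$ with $m\varrho\in V$ is at most $\#\{m\mid m\varrho\in F\}$, and
$$\int_W\#\{m\mid m\varrho\in F\}\,d\mu(\varrho)=\sum_{m\in M}\mu(mW\cap F)\leqslant k\mu(F)<\infty .$$
So this number is finite almost everywhere on $W$. There are finitely many $\Pi$ modulo $M$ and countably many $b$. By Lemma 3.5, almost every point of $W$ lies in $\Omega$. ∎

**5.3. Theorem.** *Let $3g-2+n\geqslant1$ and $a\in\,]0,\pi[^{n+1}$. For $\varrho\in R(a)$, the following conditions are equivalent.*

**a.** *The point $\varrho$ is wandering.*

**b.** *The energy $E(\cdot,\varrho)$ is proper, i.e., $\varrho\in\Omega$.*

**c.** *The representation $\varrho$ is totally hyperbolic, and $\varrho$ or $\overline\varrho$ is extremal.*

**d.** *Either $\varrho\in h_aT_s(a)$ or $\overline\varrho\in h_{\overline a}T_s(\overline a)$.*

*For $g=0$, they are also equivalent to $\operatorname{sys}\varrho>0$.*

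*Holonomy and mirror holonomy give an $M$-equivariant homeomorphism of $T_s(a)\sqcup T_s(\overline a)$ onto the open set $\Omega\cap R(a)$, on which $M$ acts properly discontinuously. Almost every point outside this set has a nondiscrete orbit, and every irreducible point outside it is a limit of such points.*

**Proof.** The implication **b**⇒**a** is Lemma 3.4, and **d**⇒**b** is Proposition 5.1.

**a**⇒**c**. By Remark 2.2, $\varrho$ is totally hyperbolic, hence irreducible. Some neighbourhood of $\varrho$ has no recurrent points. By Proposition 5.2, $\varrho$ is a limit of points of $\Omega\cap R(a)$. These are extremal up to mirror by Lemma 3.4, and the volume is locally constant on $R(a)$.

**c**⇒**d**. We may assume that $\varrho$ is extremal. By Proposition 4.2, $\varrho=h_aX$. As the cone angles are less than $2\pi$, a shortest path $\alpha$ from $c_j$ to $c_k$ has no cone point in its interior. So it is a simple arc with $|\alpha|_\varrho=\operatorname{dist}_X(c_j,c_k)$. By Remark 2.3, $X$ is sparse.

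Condition **d** implies $\operatorname{sys}\varrho>0$ by Proposition 5.1. For $g=0$, this in turn implies **c** by Lemma 3.6b.

The map $T_s(a)\sqcup T_s(\overline a)\to\Omega\cap R(a)$ is therefore onto. The images of its two parts have volumes of opposite signs, so it is injective by Lemma 3.4. It is a local homeomorphism by Remark 2.7.

A recurrent point with a finite stabilizer has a nondiscrete orbit. By Proposition 5.2 and Remark 2.1, this applies to almost every point outside $\Omega$. Finally, let $\varrho\notin\Omega$ be irreducible. If neither $\varrho$ nor $\overline\varrho$ is extremal, then a neighbourhood of $\varrho$ misses $\Omega$. Otherwise, some curve is elliptic or parabolic by **c** and Remark 2.6a. By Remark 2.2, every neighbourhood of $\varrho$ then contains a nonempty open set that misses $\Omega$. ∎

The condition $\operatorname{sys}\varrho>0$ cannot be weakened to total hyperbolicity for all angles. For $g=0$ and $a=(\frac\pi2,\frac\pi2,\frac\pi2,\frac\pi2)$, there are no wandering points, while the points of irrational slope in the model $\mathbb R^2/\pm1$ of [AGLR, Remark 4.6.4] are totally hyperbolic.

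**5.4. Theorem.** *Let $3g-2+n\geqslant1$ and let $C$ be a component of $R(a)$. The stabilizer of $C$ in $M$ acts properly discontinuously on $C$ iff, after possibly replacing $(a,C)$ by its mirror,*

- *$a_j+a_k\geqslant\pi$ for all $j\ne k$,*
- *$A(a)>0$ and $C$ consists of extremal points.*

*If $a_j+a_k\geqslant\pi$ for all $j\ne k$ and $A(a)>0$, then the extremal points form exactly one component $C$, and $h_a:T\to C$ is an $M$-equivariant homeomorphism. So $C/M$ is the space of hyperbolic surfaces of genus $g$ with labeled cone points of apex curvatures $2a_0,\dots,2a_n$.*

**Proof.** Assume the inequalities. By Remark 2.6a and Proposition 4.2, the set of extremal points equals $h_aT$. It is open, closed, and connected, hence a component. Every $X\in T$ is sparse, and Theorem 5.3 applies.

Conversely, suppose that the action on $C$ is properly discontinuous. As $C$ is open, all its points are wandering. By Theorem 5.3, after possibly taking mirrors, $A(a)>0$ and $C$ meets $h_aT$. So $C$ consists of extremal points and contains $h_aT$. Every $h_aX$ is then totally hyperbolic, and every $X$ is sparse by the argument for **c**⇒**d**. By Remark 2.8, $a_j+a_k\geqslant\pi$ for all $j\ne k$. ∎

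**5.5. Remark.** The condition $A(a)>0$ is automatic for $g\geqslant1$. For $g=0$, the inequalities $a_j+a_k\geqslant\pi$ sum to $\sum_ja_j\geqslant\frac{(n+1)\pi}2$. So they imply $A(a)>0$ unless $n=3$ and all $a_j=\frac\pi2$. Thus the exceptional case in [AGLR, Theorem 4.6.3] is the only one, for all $g$ and $n$.
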